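\documentclass[reqno]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\one}{\mathbf{1}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\F}{\mathcal F}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathbf e}
\DeclareMathOperator{\wid}{width}
\DeclareMathOperator{\dist}{dist}

\keywords{Self-interacting random walk, convex hull, rancher, extremal investor, superdiffusivity}
\subjclass[2020]{60K35, 60G50, 60D05}

\begin{document}

\title[The walk that avoids its convex hull]{The Random Walk That Avoids Its Convex Hull:\\ Superdiffusive Fluctuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

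\begin{abstract}
Angel, Benjamini and Vir\'ag introduced a planar walk with unit steps that never enters the convex hull of its past, together with a one-dimensional relative called the \emph{extremal investor}. On the basis of simulations they predicted that both processes are superdiffusive, deviating from a straight line by about $n^{3/4}$ in $n$ steps. We prove that both are superdiffusive. Almost surely the deviation is at least $n^{3/5-o(1)}$ for the planar walk, and at least $n^{2/3-o(1)}$ for the critical investor. The value $3/4$ itself remains open.
\end{abstract}

\maketitle
\allowdisplaybreaks

\section{Introduction}

Imagine a rancher who drags an elastic fence behind her and refuses to walk on land that she has already enclosed. Each of her steps has length one, and its direction is uniform among those that do not lead into the enclosure. The fence pushes her forward, and in simulations the ranch soon becomes a long thin sliver. This paper is about how thin it can be.

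The model is due to Angel, Benjamini and Vir\'ag~\cite{ABV}, who showed that the $\limsup$ of the speed is positive. Zerner~\cite{Zerner} proved the same for the $\liminf$, and Comets, Menshikov and Wade~\cite{CMW} obtained a limiting speed and direction for a version with finite memory. See~\cite{Pemantle} for the wider family of self-interacting processes. The simulations in~\cite{ABV} indicate that the width of the path after $n$ steps grows like $n^{3/4}$. The same exponent was observed there for the critical \emph{extremal investor}, a price process whose drift is the average of its best and worst past rates of return.

A random walk with independent bounded steps and a drift has width at most of order $n^{1/2}$. The prediction therefore says that the memory of these processes changes their scaling, and a first question is whether their fluctuation exponent exceeds $1/2$ at all. To our knowledge this was open for both models. Theorem~\ref{thm:main} answers it affirmatively, with the lower bounds $3/5$ and $2/3$. We do not reach $3/4$, and we prove no upper bound. The result is thus of the same kind as the superdiffusivity bounds of Licea, Newman and Piza~\cite{LNP} in first-passage percolation.

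Two features make the planar walk hard to handle. Its next step may depend on an arbitrarily old point of the path, so that no renewal structure is apparent. Moreover the interaction is a hard constraint, and a small deformation of a long admissible path is usually not admissible.

We deal with the first difficulty by showing that a thin path rarely sees its distant past. This makes it cheap to bend the path. Deriving fluctuations from a cheap local use of a symmetry is the idea behind the Mermin--Wagner theorem~\cite{MW}, particularly in the form given by Pfister~\cite{Pfister}; see also Chatterjee~\cite{Chatterjee}. For the second difficulty we let the deformation depend on the path, in the spirit of Richthammer's work~\cite{Richthammer} on particles with a hard core. Apart from standard martingale inequalities, the proofs are self-contained.

\smallskip
\textbf{Organization of the paper.}
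Section~\ref{sec:statements} contains the definitions, the results and an outline of the argument. Theorem~\ref{thm:main} is proved for the planar walk in Section~\ref{sec:planar} and for the investor in Section~\ref{sec:investor}. Proposition~\ref{prop:speed} is proved in Appendix~\ref{sec:speed}.

\section{Statements}\label{sec:statements}

The \emph{planar walk} $(X_n)_{n\ge0}$ starts at $X_0=0\in\mathbb R^2$. Let $K_n$ be the convex hull of $X_0,\dots,X_n$, and let $\F_n=\sigma(X_0,\dots,X_n)$. Given $\F_n$, the step $S_{n+1}=X_{n+1}-X_n$ is uniform on the set $A_n$ of unit vectors $s$ for which the segment from $X_n$ to $X_n+s$ misses the interior of $K_n$. We write $w_n$ for the largest distance of one of the points $X_0,\dots,X_n$ from the line through $X_0$ and $X_n$.

We begin with a version of the positive speed theorem of~\cite{Zerner} that applies to every piece of the path.

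\begin{proposition}\label{prop:speed}
Let $c_0=1/2000$. There are constants $c,C>0$ such that, for all $m\ge0$ and $t\ge1$,
\[
\PP\big(|X_{m+t}-X_m|<c_0t\big)\;\le\;Ce^{-ct}\,.
\]
\end{proposition}

The \emph{critical extremal investor} is the real-valued process given by $x_0=0$, $x_1=\xi_1$ and
\[
x_{n+1}\;=\;x_n+\frac{r_n^++r_n^-}{2}+\xi_{n+1}\,,\qquad n\ge1\,,
\]
where the $\xi_n$ are independent standard Gaussian variables and
\[
r_n^+\;=\;\max_{0\le j<n}\frac{x_n-x_j}{n-j}\,,\qquad
r_n^-\;=\;\min_{0\le j<n}\frac{x_n-x_j}{n-j}\,.
\]
For this process we put $w_n=\max_{k\le n}|x_k-\frac kn x_n|$.

\begin{theorem}\label{thm:main}
Almost surely,
\begin{enumerate}[a)]
\item the planar walk satisfies $\displaystyle\liminf_{n\to\infty}\frac{\log w_n}{\log n}\ge\frac35$;
\smallskip
\item the critical extremal investor satisfies $\displaystyle\liminf_{n\to\infty}\frac{\log w_n}{\log n}\ge\frac23$.
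\end{enumerate}
\end{theorem}

In part a) we prove slightly more: the bound holds for $\wid(K_n)$, the smallest width of a strip containing $K_n$. This quantity is nondecreasing in $n$ and is at most $2w_n$.

\subsection{Idea of the proof for the planar walk}

In this outline we ignore logarithms. Suppose that the first $2n$ steps fit in a strip of width $W$, and rotate the first half of the path about $X_n$ by an angle $\delta$ slightly larger than $W/n$. The result is visibly bent. If the bent path is about as likely as the original one, for many different values of $\delta$, then thin paths must be unlikely.

The rotation changes the set of allowed steps only when one of its ends points, or nearly points, to the first half of the path. At such times the walk has a uniformly positive chance of pushing the hull sideways. A thin path therefore has only about $W$ of them.

At each of these times an end of the allowed arc moves by about $\delta$. The total cost in squared Hellinger distance is then $W\delta$, which only gives the exponent $1/2$. To do better, we adjust the steps that fall within an angle $\eta$ of that end, so that they fit the new arc. This lowers the cost to $W\delta^2/\eta$. The adjusted steps disturb later arcs, but there are only about $W\eta$ of them, so this adds $W\eta\delta$. With $\eta=\sqrt\delta$ the total is $W\delta^{3/2}$, which is small as long as $W\ll n^{3/5}$.

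The investor has a smooth step density. No adjustment is needed, and the cost is $W\delta^2$, which is small as long as $W\ll n^{2/3}$.

\subsection{Open problems}

The main problem is still the conjecture of~\cite{ABV} that the exponent equals $3/4$. We mention two intermediate questions.

$\bullet$ Does the bound $2/3$ hold for the planar walk? One could try to iterate the adjustment. The obstacle is that two vertices of the hull may be very close, and the direction of the edge between them is then very sensitive to perturbations.

$\bullet$ Is there an $\varepsilon>0$ such that the planar walk satisfies $w_n\le n^{1-\varepsilon}$ for all large $n$? Together with Proposition~\ref{prop:speed}, this would show that $X_n/|X_n|$ converges.

\section{Proof of Theorem~\ref{thm:main} for the planar walk}\label{sec:planar}

We identify $\mathbb R^2$ with $\mathbb C$. The imaginary unit is $\ii$, the scalar product is $z\cdot z'$, and $\mathbb S$ is the unit circle. The letters $c,C$ denote positive constants whose values may change.

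We first record some elementary geometry. The set of outer normals of the hull at the current position is
\[
N_k\;=\;\{u\in\mathbb S:\ u\cdot X_j\le u\cdot X_k\text{ for all }j\le k\}\,.
\]
By separation of convex sets, $s\in A_k$ if and only if $s\cdot u\ge0$ for some $u\in N_k$. After the step $s$, such a $u$ is still an outer normal. Hence
\begin{equation}\label{eq:chain}
N_k\cap N_{k+1}\neq\varnothing\qquad\text{for all }k\ge0\,.
\end{equation}
Almost surely the points $X_j$ are distinct and $K_2$ has nonempty interior, and we assume this from now on.

For $k\ge1$ the vectors $X_j-X_k$, $j<k$, have arguments $\varphi_{k,j}$ lying in an interval of length $\pi$. These are unique up to a common multiple of $2\pi$. Put
\[
a_k=\max_{j<k}\varphi_{k,j}\,,\qquad b_k=2\pi+\min_{j<k}\varphi_{k,j}\,,\qquad \omega_k=2\pi-(b_k-a_k)\in[0,\pi]\,.
\]
Then $A_k=\{e^{\ii\theta}:a_k\le\theta\le b_k\}$ and $N_k=\{e^{\ii\theta}:a_k+\frac\pi2\le\theta\le b_k-\frac\pi2\}$. If $\nu_k$ is the midpoint of $N_k$, then
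\begin{equation}\label{eq:drift}
\EE[S_{k+1}\mid\F_k]\;=\;\frac{2\sin(\omega_k/2)}{2\pi-\omega_k}\,\nu_k\,.
\end{equation}

Write $f_r(z)=\min\{1,r/|z|\}$. The angle between two vectors $z$ and $z'$ is at most $\pi f_{|z-z'|}(z)$. Each step has conditional density at most $1/\pi$ on $\mathbb S$, so the walk lands in a given disc of radius $t$ with conditional probability at most $Ct$. Consequently, for $0<r\le1/2$ and every $\F_k$-measurable point $z$,
\begin{equation}\label{eq:anti}
\EE\big[f_r(X_{k+1}-z)\mid\F_k\big]\;\le\;Cr\log(1/r)\,.
\end{equation}

Next we describe how the bent path will be compared with the original one. The argument is a standard use of Hellinger processes, see~\cite[Chapters IV and V]{JS}. Let $S=(S_1,\dots,S_m)$ be any random sequence in which $S_{k+1}$ has conditional density $p(S_1,\dots,S_k;\cdot)$ with respect to a fixed reference measure. Let $T=(T_1,\dots,T_m)$ be adapted to a filtration $(\F_k)$, and let $q_k$ be the conditional density of $T_{k+1}$ given $\F_k$. Put $p_k=p(T_1,\dots,T_k;\cdot)$ and
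\[
\Lambda_k=\prod_{j<k}\frac{p_j(T_{j+1})}{q_j(T_{j+1})}\,,\qquad
H_k=\frac12\,\one\{\Lambda_k>0\}\int\big(\sqrt{p_k}-\sqrt{q_k}\big)^2\,.
\]

\begin{lemma}\label{lem:compare}
For every measurable set $E$ and every $\varepsilon\in(0,1)$,
\[
\PP\Big(T\in E\,,\ \sum_{k<m}H_k\le\varepsilon\Big)\;\le\;4\,\PP(S\in E)+8\varepsilon\,.
\]
\end{lemma}

\begin{proof}
Let $\sigma$ be the first $k<m$ with $H_0+\dots+H_k>\varepsilon$, and let $\sigma=m$ if there is none. This is a stopping time. Since $\EE[\sqrt{\Lambda_{k+1}}\mid\F_k]=(1-H_k)\sqrt{\Lambda_k}$, the process
\[
\sqrt{\Lambda_{k\wedge\sigma}}\prod_{j<k\wedge\sigma}(1-H_j)^{-1}
\]
is a martingale with mean one. As $\prod_{j<\sigma}(1-H_j)\ge1-\varepsilon$, we get $\EE\sqrt{\Lambda_\sigma}\ge1-\varepsilon$. Also $\EE\Lambda_\sigma\le1$. Therefore $\EE(1-\sqrt{\Lambda_\sigma})^2\le2\varepsilon$, and $\PP(\Lambda_\sigma<1/4)\le8\varepsilon$.

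On the event in the statement we have $\sigma=m$. Finally, integrating out one step at a time,
\[
\PP(T\in E,\ \Lambda_m\ge1/4)\;\le\;4\,\EE\big[\Lambda_m\one\{T\in E\}\big]\;\le\;4\,\PP(S\in E)\,.\qedhere
\]
\end{proof}

For the planar walk, $p(s_1,\dots,s_k;\cdot)$ is the uniform density on the steps allowed after $s_1,\dots,s_k$. If no step is allowed we define it arbitrarily.

Fix $1/2<\gamma<\beta<3/5$. Throughout this section $n$ is large, and
\begin{equation}\label{eq:parameters}
W=n^\gamma,\qquad \Delta=n^{\beta-1},\qquad \delta_0=n^{(\beta+\gamma)/2-1},\qquad L=\lceil\log^2n\rceil\,.
\end{equation}
Thus $W/n\ll\delta_0\ll\Delta$. We also put
\[
\eta=\sqrt\Delta\,,\qquad M=L^2\Delta n\,,\qquad C_1=\pi/c_0\,,\qquad C_2=C_1+4/c_0^2\,.
\]
We write $F\lesssim F'$ if $F\le L^CF'$ for all large $n$.

Let $\ee=X_n/|X_n|$. For $n<k\le2n$, let
\[
J_k=\{u\in\mathbb S:\ |u\cdot\ee|\le\tau_k\}\,,\qquad \tau_k=\frac{C_2\Delta n}{k-n}\,.
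\]
These sets of nearly transverse directions are $\F_n$-measurable and decrease with $k$.

\begin{definition}
A time $k\in(n,2n]$ is \emph{exposed} if there is $u\in J_k$ such that
\[
\max_{j\le k}\,u\cdot(X_j-X_k)\;\le\;\frac1{100L}\,.
\]
\end{definition}

For $n\le k\le2n$, let $G_k\in\F_k$ be the event that the following four conditions hold.
\begin{enumerate}
\item[(G1)] $|X_\ell-X_j|\ge c_0(\ell-j)$ whenever $0\le j<\ell\le k$ and $\ell-j\ge L$.
\item[(G2)] For $L\le\ell\le k$, no strip of width $1/4$ contains $X_{\ell-L},\dots,X_\ell$.
\item[(G3)] $\wid(K_k)\le W$.
\item[(G4)] At most $M$ times in $(n,k]$ are exposed.
\end{enumerate}
The events $G_k$ decrease with $k$. Under (G1) and (G3), the triangle $X_0X_nX_j$ has area at most $nW$ for each $j\le k$, while $|X_n|\ge c_0n$. Hence
\begin{equation}\label{eq:strip}
\dist(X_j,\mathbb R\ee)\;\le\;2W/c_0\qquad\text{for all }j\le k\,.
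\end{equation}

For a sequence of steps $t=(t_1,\dots,t_{2n})$, let $\Theta(t)$ be the oriented angle from $t_1+\dots+t_n$ to $t_{n+1}+\dots+t_{2n}$. We set $\Theta(t)=0$ if one of the two sums vanishes.

\begin{lemma}\label{lem:good}
For large $n$, we have $\PP(\wid(K_{2n})\le W)\le\PP(G_{2n})+1/n$.
\end{lemma}

\begin{lemma}\label{lem:bend}
For large $n$ and every $\delta\in(0,\Delta]$ there is an adapted sequence of unit steps $T=(T_1,\dots,T_{2n})$, with conditional densities, such that
\begin{enumerate}[i)]
\item $\dist(\Theta(T)-\delta,\pi\mathbb Z)<\delta_0/2$ on $G_{2n}$;
\item $\EE\big[\one_{G_{2n}}\sum_{k<2n}H_k\big]\lesssim n\Delta^{5/2}+\eta$, uniformly in $\delta$.
\end{enumerate}
\end{lemma}

These lemmas are proved in Sections~\ref{sec:good} and~\ref{sec:bend}. We first deduce the theorem from them.

\begin{proof}[Proof of Theorem~\ref{thm:main} a)]
The sets
\[
E_j=\{t:\ \dist(\Theta(t)-j\delta_0,\pi\mathbb Z)<\delta_0/2\}\,,\qquad 1\le j\le\Delta/\delta_0\,,
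\]
are disjoint. So $\PP(S\in E_j)\le2\delta_0/\Delta$ for one of them. Apply Lemma~\ref{lem:bend} with $\delta=j\delta_0$. Since $n\Delta^{5/2}=n^{(5\beta-3)/2}$ and $\beta<3/5$, there is $\kappa>0$ such that the expectation in ii) is at most $n^{-2\kappa}$ for large $n$. Markov's inequality and Lemma~\ref{lem:compare}, with $\varepsilon=n^{-\kappa}$, give
\[
\PP(G_{2n})\;\le\;n^{-\kappa}+\PP\Big(T\in E_j\,,\ \sum_{k<2n}H_k\le n^{-\kappa}\Big)\;\le\;9n^{-\kappa}+8\delta_0/\Delta\,.
\]
By Lemma~\ref{lem:good}, it follows that $\PP(\wid(K_{2n})\le n^\gamma)\le Cn^{-c}$.

We apply the Borel--Cantelli lemma along powers of two and use that the width is monotone. Almost surely $\wid(K_m)\ge(m/4)^\gamma$ for all large $m$. Letting $\gamma$ increase to $3/5$ completes the proof.
\end{proof}

\subsection{Counting outer normals}

The next lemma says that the walk cannot often face a given set of directions without advancing in them. It is also the basis of Proposition~\ref{prop:speed}. Fix $m\ge0$, and for $k\ge m$ and $u\in\mathbb S$ put
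\[
h_k(u)\;=\;\max_{m\le j\le k}u\cdot(X_j-X_m)\,.
\]

\begin{lemma}\label{lem:count}
Let $J$ be an $\F_m$-measurable closed arc of length at most $\pi/3$, with endpoints $u$ and $v$. Let $V$ be the number of $k\in[m,m+t)$ with $N_k\cap J\ne\varnothing$. Then, for every $a>0$,
\[
\PP\Big(V\ge40\big(h_{m+t}(u)+h_{m+t}(v)\big)+a\Big)\;\le\;e^{-a/1600}\,.
\]
\end{lemma}

\begin{proof}
Let $d_k(u)=h_k(u)-u\cdot(X_k-X_m)\ge0$, and define $d_k(v)$ in the same way. Put $D_k=\min\{d_k(u),d_k(v)\}$ if $N_k$ lies in the interior of $J$, and $D_k=0$ otherwise. Consider
\[
\Psi_k\;=\;h_k(u)+h_k(v)-D_k/4\,,
\]
and note that $\Psi_m=0$. Since $N_k$ is connected, there are three cases. In each we find a variable $\zeta_k$ with $\Psi_{k+1}-\Psi_k\ge\zeta_k$.

\smallskip
\textbf{(1)} $N_k\cap J=\varnothing$. By~\eqref{eq:chain}, $N_{k+1}$ is not contained in $J$. So $D_k=D_{k+1}=0$, and we take $\zeta_k=0$.

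\smallskip
\textbf{(2)} $N_k$ contains an endpoint of $J$, say $u$. Then $d_k(u)=D_k=0$ and $D_{k+1}\le d_{k+1}(u)\le1$. We take $\zeta_k=(u\cdot S_{k+1})^+-1/4$. Every $s$ with $s\cdot u\ge0$ is allowed, so
\[
\EE[\zeta_k\mid\F_k]\;\ge\;1/\pi-1/4\;\ge\;1/20\,.
\]

\textbf{(3)} $N_k$ lies in the interior of $J$. Say $D_k=d_k(u)$. Then
\[
D_{k+1}\;\le\;d_{k+1}(u)\;=\;D_k+h_{k+1}(u)-h_k(u)-u\cdot S_{k+1}\,,
\]
so we may take $\zeta_k=u\cdot S_{k+1}/4$. Here $\omega_k\ge2\pi/3$ and $u\cdot\nu_k\ge1/2$. By~\eqref{eq:drift},
\[
\EE[\zeta_k\mid\F_k]\;\ge\;\frac18\cdot\frac{\sqrt3}{4\pi/3}\;\ge\;\frac1{20}\,.
\]

In cases (2) and (3) the variable $\zeta_k-1/40$ is bounded by one in absolute value and has conditional mean at least $1/40$. Since $e^{-y}\le1-y+y^2$ for $|y|\le1$, the conditional expectation of $\exp\{-(\zeta_k-1/40)/40\}$ is at most one. Therefore
\[
\EE\exp\Big\{\frac1{40}\Big(\frac V{40}-\sum_{k=m}^{m+t-1}\zeta_k\Big)\Big\}\;\le\;1\,.
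\]
As $\sum\zeta_k\le\Psi_{m+t}\le h_{m+t}(u)+h_{m+t}(v)$, the claim follows from Markov's inequality.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:good}}\label{sec:good}

We use the following elementary bound, here and in Section~\ref{sec:investor}. Suppose that in a finite time interval some times $k$ are declared \emph{trials}, in an $\F_k$-measurable way. Suppose also that the success of a trial at time $k$ is $\F_{k+1}$-measurable and has conditional probability at least $p$. Then
\begin{equation}\label{eq:trials}
\PP\Big(\frac p2\,\#\{\text{trials}\}\ge\#\{\text{successes}\}+L\Big)\;\le\;e^{-L}\,,
\end{equation}
because $\exp(\frac p2\#\{\text{trials}\}-\#\{\text{successes}\})$ is a supermartingale.

By Proposition~\ref{prop:speed}, condition (G1) fails for $k=2n$ with probability at most $Cn^2e^{-cL}$.

Each $A_k$ contains a half circle. So, with conditional probability at least $1/4$, the angle between $S_k$ and $S_{k+1}$ lies in $[\pi/4,3\pi/4]$. In that case the triangle $X_{k-1}X_kX_{k+1}$ has width greater than $1/4$. Thus (G2) fails with probability at most $2n(3/4)^{L-1}$.

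It remains to count the exposed times. We claim that if $k$ is exposed and (G2) holds up to time $k$, then
\begin{equation}\label{eq:success}
\PP(N_{k+1}\cap J_k\ne\varnothing\mid\F_k)\;\ge\;\frac1{100L}\,.
\end{equation}
Let $u\in J_k$ be as in the definition of an exposed time, and let $v\in N_k$. For $k-L\le j\le k$,
\[
-|u+v|\,L\;\le\;u\cdot(X_j-X_k)\;\le\;\frac1{100L}\,.
\]
So (G2) forces $|u+v|\ge1/(5L)$. The unit vector $s_0=(u+v)/|u+v|$ satisfies $s_0\cdot u=s_0\cdot v\ge1/(10L)$. Every $s\in\mathbb S$ with $|s-s_0|\le1/(20L)$ therefore has $s\cdot v>0$ and $s\cdot u>1/(100L)$. Such a step is allowed and puts $u$ in $N_{k+1}$. These steps form an arc of length at least $1/(10L)$, which proves~\eqref{eq:success}.

Now let $\rho\le n$ be a power of two, and consider the exposed times in $[n+\rho,n+2\rho)$. If $\tau_{n+\rho}>1/2$, there are at most $\rho\le2C_2\Delta n$ of them.

Otherwise $J_{n+\rho}$ consists of two arcs of length at most $\pi/3$. We apply Lemma~\ref{lem:count} to each, with $m=n$, $t=\min\{2\rho,n\}$ and $a=L$. Under (G1) and (G3) for $k=2n$, the bound~\eqref{eq:strip} gives, for $u\in J_{n+\rho}$,
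\[
h_{n+t}(u)\;\le\;2\rho\,\tau_{n+\rho}+2W/c_0\;\le\;C\Delta n\,.
\]
So, outside an event of probability $2e^{-L/1600}$, conditions (G1) and (G3) imply that at most $C\Delta n$ times $k\in[n,n+t]$ satisfy $N_k\cap J_{n+\rho}\ne\varnothing$. We now use~\eqref{eq:trials} and~\eqref{eq:success}. Outside a further event of probability $e^{-L}$, conditions (G1)--(G3) imply that at most $CL\Delta n$ times in $[n+\rho,n+2\rho)$ are exposed.

Summing over $\rho$ gives at most $CL\Delta n\log n\le M$ exposed times. The exceptional events have total probability at most $1/n$ for large $n$. \qed

\subsection{Proof of Lemma~\ref{lem:bend}}\label{sec:bend}

We construct the bent path, and then estimate its cost.

\smallskip
\textbf{Step 1: the construction.}
Let $Z$ be the path obtained by rotating the first half of $X$:
\[
Z_j=X_n+e^{-\ii\delta}(X_j-X_n)\quad(j\le n)\,,\qquad Z_j=X_j\quad(j\ge n)\,.
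\]
Put $n_1=n+\lceil1/\eta\rceil$, which exceeds $n+L$. We call a time $k\in[n,2n)$ \emph{active} if $k\ge n_1$ and $G_k$ holds.

Let $k$ be active and $j<n$. Then $|Z_j-X_j|\le\Delta(n-j)$ and $|X_j-X_k|\ge c_0(k-j)$. Hence $Z_j-X_k$ has an argument $\varphi_{k,j}+\epsilon_{k,j}$ with $|\epsilon_{k,j}|\le C_1\Delta$. We put $\epsilon_{k,j}=0$ if $j\ge n$ or if $k$ is not active. Define $\alpha_k$ and $\alpha_k'$ by
\[
a_k+\alpha_k=\max_{j<k}(\varphi_{k,j}+\epsilon_{k,j})\,,\qquad
b_k+\alpha_k'=2\pi+\min_{j<k}(\varphi_{k,j}+\epsilon_{k,j})\,.
\]
Both are $\F_k$-measurable and at most $C_1\Delta$ in absolute value. Since $\Delta/\eta\to0$, the map
\[
g_k(\theta)\;=\;\theta+\alpha_k\Big(1-\frac{\theta-a_k}\eta\Big)^++\alpha_k'\Big(1-\frac{b_k-\theta}\eta\Big)^+
\]
is an increasing bijection from $[a_k,b_k]$ onto $[a_k+\alpha_k,b_k+\alpha_k']$. The latter interval has length between $3$ and $2\pi$.

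For $k\le n$ put $T_k=e^{-\ii\delta}S_k$. For $k\ge n$ write $S_{k+1}=e^{\ii\theta}$ with $\theta\in[a_k,b_k]$, and put $T_{k+1}=e^{\ii g_k(\theta)}$. Finally let $Y_k=Z_0+T_1+\dots+T_k$. Then $Y_k=Z_k$ for $k\le n_1$. By rotation invariance, $H_k=0$ for $k<n$.

\smallskip
\textbf{Step 2: few steps are changed.}
Suppose that $\alpha_k\ne0$. Then $k$ is active, and
\begin{equation}\label{eq:contact}
\psi_k\;:=\;\max_{j<n}\varphi_{k,j}\;\in\;[a_k-C_1\Delta,\,a_k]\,,
\end{equation}
since otherwise the maximum defining $a_k$ would be unaffected by the $\epsilon_{k,j}$. By (G1) and~\eqref{eq:strip}, the component of $e^{\ii\psi_k}$ orthogonal to $\ee$ has size at most $4W/(c_0^2(k-n))$. As $W\le\Delta n$, that of $e^{\ii a_k}$ has size at most $\tau_k$. In other words,
\begin{equation}\label{eq:normal}
\alpha_k\ne0\quad\Longrightarrow\quad \ii e^{\ii a_k}\in N_k\cap J_k\,.
\end{equation}
In particular $k$ is exposed. The same holds if $\alpha_k'\ne0$, by symmetry.

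By (G4), there are always at most $M$ times $k$ with $(\alpha_k,\alpha_k')\ne(0,0)$. For $\ell>n$ let $I_\ell=\one\{T_\ell\ne S_\ell\}$. A step is changed only if it falls within angle $\eta$ of an end of the allowed arc. Therefore
\begin{equation}\label{eq:kicks}
|T_\ell-S_\ell|\le C_1\Delta I_\ell\,,\qquad \sum_{\ell>n}I_\ell\le M\,,\qquad \EE\sum_{\ell>n}I_\ell\le M\eta\,.
\end{equation}

We can now prove i). We have $Y_n-Y_0=e^{-\ii\delta}X_n$, and $Y_{2n}-Y_n$ differs from $X_{2n}-X_n$ by at most $C_1\Delta M\le W$. On $G_{2n}$, condition (G1) and~\eqref{eq:strip} then give
\[
\dist(\Theta(T)-\delta,\pi\mathbb Z)\;\le\;CW/n\;<\;\delta_0/2\,.
\]

\textbf{Step 3: the cost of one step.}
For $k\ge n$, let $\mu_k$ be the maximum over $j<k$ of the angle between $Y_j-Y_k$ and $e^{\ii(\varphi_{k,j}+\epsilon_{k,j})}$. We count this angle as $\pi$ if $Y_j=Y_k$. We claim that, on $G_k$,
\begin{equation}\label{eq:onestep}
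H_k\;\le\;\frac{C\Delta^2}\eta\,\one\{(\alpha_k,\alpha_k')\ne(0,0)\}+CL\mu_k\,.
\end{equation}
Since $H_k\le1$, we may assume that $\mu_k\le1/(100L)$. We may also assume that $\Lambda_k>0$. Then each of the first $k$ steps of $Y$ was allowed, so the vectors $Y_j-Y_k$, $j<k$, lie in a closed half plane. They have arguments $\varphi_j'$ with
\[
|\varphi_j'-\varphi_{k,j}-\epsilon_{k,j}|\le\mu_k\,,\qquad\text{and hence}\qquad|\varphi_j'-\varphi_{k,j}|\le\frac1{50L}\,.
\]

We check that the steps allowed after $Y_0,\dots,Y_k$ form the arc
\begin{equation}\label{eq:newarc}
\big[\max_j\varphi_j'\,,\ 2\pi+\min_j\varphi_j'\big]\,.
\end{equation}
This is clear if $\max\varphi'-\min\varphi'<\pi$. Otherwise $\omega_k\ge\pi-1/(25L)$. By (G2), some $X_j$ with $k-L\le j<k$ is at distance more than $1/8$ from the line $X_k+\mathbb Re^{\ii a_k}$. For this $j$,
\[
\frac1{8L}\;<\;a_k-\varphi_{k,j}\;<\;\pi-\frac1{8L}\,.
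\]
It follows that both $\max\varphi'-\varphi_j'$ and $\varphi_j'-\min\varphi'$ lie in $(0,\pi)$. The three corresponding vectors lie in a half plane, which forces $\max\varphi'-\min\varphi'=\pi$. The allowed set is then the half circle~\eqref{eq:newarc}.

Let $\tilde q_k$ be the uniform density on the arc $[a_k+\alpha_k,b_k+\alpha_k']$. Its ends are within $\mu_k$ of those of~\eqref{eq:newarc}, so
\[
\int\big(\sqrt{p_k}-\sqrt{\tilde q_k}\big)^2\;\le\;\int|p_k-\tilde q_k|\;\le\;C\mu_k\,.
\]
The density $q_k$ has the same support as $\tilde q_k$, and the two agree if $\alpha_k=\alpha_k'=0$. In general $q_k/\tilde q_k=1+O(\Delta/\eta)$ on two arcs of length $O(\eta)$, and $q_k/\tilde q_k=1+O(\Delta)$ on the rest of the support. Thus $\int(\sqrt{q_k}-\sqrt{\tilde q_k})^2\le C\Delta^2/\eta$. The triangle inequality gives~\eqref{eq:onestep}.

\smallskip
\textbf{Step 4: the effect of the changed steps.}
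We show that
\begin{equation}\label{eq:mu}
\EE\sum_{k=n}^{2n-1}\mu_k\one_{G_k}\;\lesssim\;\eta+\Delta M\eta\,.
\end{equation}
For $n\le k<n_1$ we have $Y_j=Z_j$ for all $j\le k$, and the $\epsilon_{k,j}$ vanish. So on $G_k$,
\[
\mu_k\;\le\;C_1\Delta+\pi\sum_{k-L<j<n}f_{\Delta L}(X_k-X_j)\,.
\]
By~\eqref{eq:anti}, these times contribute $\lesssim\Delta/\eta=\eta$.

Now let $k$ be active. The vector $Y_j-Y_k$ differs from $Z_j-X_k$ by at most $C_1\Delta\sum_{\max\{j,n\}<\ell\le k}I_\ell$. If $j\le k-L$, then $|Z_j-X_k|\ge c_0(k-j)/2$. If $j>k-L$, then $j>n$ and $Z_j=X_j$. Hence
\begin{equation}\label{eq:split}
\mu_k\;\le\;C\Delta\sum_{n<\ell\le k}\frac{I_\ell}{k-\ell+1}+C\sum_{k-L<j<\ell\le k}I_\ell\,f_\Delta(X_k-X_j)\,.
\end{equation}
We sum over $k$ and take expectations. By~\eqref{eq:kicks}, the first sum contributes $\lesssim\Delta M\eta$. So do the terms of the second sum with $\ell<k$, by conditioning on $\F_{k-1}$ and using~\eqref{eq:anti}.

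The terms with $\ell=k$ need more care, because a changed step may itself land close to an earlier point. Write $k=r+1$, so that $r+1-L<j\le r$. We treat the steps changed at the end $a_r$ of the arc, the end $b_r$ being symmetric. Let
\[
z_{r,j}\;=\;X_r+e^{\ii a_r}-X_j\,.
\]
Such a step occurs only if $\alpha_r\ne0$, and has conditional probability at most $\eta$. It leaves $X_{r+1}-X_j$ within distance $\eta$ of $z_{r,j}$. If $|z_{r,j}|\ge2\eta$, its contribution to $\EE[I_{r+1}f_\Delta(X_{r+1}-X_j)\mid\F_r]$ is therefore at most $2\eta\Delta/|z_{r,j}|$. In any case the contribution is $\lesssim\Delta$, by~\eqref{eq:anti}. So it is always $\lesssim\Delta f_\eta(z_{r,j})$, and~\eqref{eq:mu} will follow from
\begin{equation}\label{eq:grazing}
\EE\sum_{r}\ \sum_{r-L<j\le r}\one\{\alpha_r\ne0\}\,f_\eta(z_{r,j})\;\lesssim\;M\eta\,.
\end{equation}
We divide the pairs $(r,j)$ with $\alpha_r\ne0$ into two classes.

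\smallskip
\emph{Either $j=r$, or $j$ is not exposed.} If $j=r$, then $|z_{r,j}|=1$. If $j$ is not exposed, take $u=\ii e^{\ii a_r}$. By~\eqref{eq:normal}, $u\in N_r$ and $u\in J_r\subset J_j$. Therefore
\[
\frac1{100L}\;<\;\max_{\ell\le j}u\cdot(X_\ell-X_j)\;\le\;u\cdot(X_r-X_j)\;=\;u\cdot z_{r,j}\;\le\;|z_{r,j}|\,.
\]
In both cases $f_\eta(z_{r,j})\le100L\eta$. There are at most $ML$ such pairs.

\smallskip
\emph{The time $j<r$ is exposed.} By~\eqref{eq:chain}, the vectors $X_\ell-X_{r-1}$ and $X_\ell-X_r$, for $\ell<n$, all lie in one half plane. We may thus choose their arguments in a common interval of length $\pi$. By (G1), the two arguments belonging to the same $\ell$ then differ by at most $\pi/(c_0(r-n))\le C\eta$. Together with~\eqref{eq:contact}, this gives $|e^{\ii a_r}-e^{\ii\psi_{r-1}}|\le C\eta$. Since $G_r\subset G_j$, the term $(r,j)$ of~\eqref{eq:grazing} is at most
\[
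C\,\one\{j\text{ is exposed}\}\,\one_{G_j}\,f_\eta\big(X_r+e^{\ii\psi_{r-1}}-X_j\big)\,.
\]
Everything here except $X_r$ is $\F_{r-1}$-measurable. By~\eqref{eq:anti}, the last factor has conditional expectation $\lesssim\eta$. By (G4), the two indicators are nonzero for at most $M$ values of $j$, and each $j$ is paired with at most $L$ values of $r$.

\smallskip
This proves~\eqref{eq:grazing}, and with it~\eqref{eq:mu}. Summing~\eqref{eq:onestep}, we conclude that
\[
\EE\Big[\one_{G_{2n}}\sum_{k<2n}H_k\Big]\;\lesssim\;\frac{M\Delta^2}\eta+\Delta M\eta+\eta\;\lesssim\;n\Delta^{5/2}+\eta\,,
\]
which is ii). \qed

\section{Proof of Theorem~\ref{thm:main} for the extremal investor}\label{sec:investor}

The argument follows the same plan, with a shear in place of the rotation. In this section $S_k=x_k-x_{k-1}$ and $\F_k=\sigma(x_0,\dots,x_k)$. The role of the width is played by
\[
v_n\;=\;\min_{\lambda\in\mathbb R}\ \max_{0\le j,k\le n}|x_k-x_j-\lambda(k-j)|\,,
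\]
which is nondecreasing in $n$ and at most $2w_n$.

\begin{proof}[Proof of Theorem~\ref{thm:main} b)]
Fix $1/2<\gamma<\beta<2/3$, and define $W,\Delta,\delta_0,L$ by~\eqref{eq:parameters}. Let $G=\{v_{2n}\le W\}$ and $\lambda=x_n/n$. On $G$, an optimal slope in the definition of $v_{2n}$ is within $W/n$ of $\lambda$. Hence
\begin{equation}\label{eq:invstrip}
|x_k-x_j-\lambda(k-j)|\;\le\;3W\qquad\text{for all }j,k\le2n\,.
\end{equation}

For $\delta\in(0,\Delta]$ put $y_k=x_k+\delta(k-n)^+$ and $T_k=y_k-y_{k-1}$. Then $H_k=0$ for $k<n$. For $k\ge n$ and $j<k$,
\[
\frac{y_k-y_j}{k-j}-\delta\;=\;\frac{x_k-x_j}{k-j}-\delta\,\frac{(n-j)^+}{k-j}\,.
\]
The last term is at most $\Delta$ in absolute value and vanishes for $j\ge n$. So $p_k$ and $q_k$ are Gaussian densities of variance one whose means differ by at most $\Delta$, and $H_k\le\Delta^2/8$. Moreover $H_k=0$ unless some slope $(x_k-x_j)/(k-j)$ with $j<n$ is within $\Delta$ of $r_k^-$ or of $r_k^+$. On $G$, the bound~\eqref{eq:invstrip} shows that for $k>n$ this requires
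\begin{equation}\label{eq:invcontact}
r_k^-\ge\lambda-\frac{4\Delta n}{k-n}\qquad\text{or}\qquad r_k^+\le\lambda+\frac{4\Delta n}{k-n}\,.
\end{equation}

We count the times satisfying the first condition; the second is symmetric. Let $\rho\le n$ be a power of two, and put $\tau=4\Delta n/\rho$ and $z_k=x_k-(\lambda-\tau)k$. Call $k\in[n+\rho,\min\{n+2\rho,2n\})$ a trial if $r_k^-\ge\lambda-\tau$. At a trial,
\[
z_k=\max_{j\le k}z_j\qquad\text{and}\qquad z_{k+1}-z_k\ge\xi_{k+1}\,.
\]
Call the trial a success if $\xi_{k+1}\ge1$, which has conditional probability greater than $1/7$. Each success raises the running maximum of $z$ by at least one. On $G$, the bound~\eqref{eq:invstrip} therefore allows at most $3W+2\rho\tau\le11\Delta n$ successes. By~\eqref{eq:trials}, there are at most $C\Delta n$ trials on $G$, outside an event of probability $e^{-L}$.

We sum over $\rho$ and over the two conditions in~\eqref{eq:invcontact}. This gives an event $G'\subset G$, with $\PP(G\setminus G')\le1/n$, on which
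\[
\sum_{k<2n}H_k\;\le\;\varepsilon\;:=\;C\Delta^3n\log n\;=\;Cn^{3\beta-2}\log n\,.
\]

Now let $\Theta(t)=\frac1n\big(\sum_{k>n}t_k-\sum_{k\le n}t_k\big)$ for $t\in\mathbb R^{2n}$. On $G$ we have $|\Theta(T)-\delta|\le2W/n<\delta_0/2$. The sets
\[
E_j=\{t:|\Theta(t)-j\delta_0|<\delta_0/2\}\,,\qquad 1\le j\le\Delta/\delta_0\,,
\]
are disjoint, so $\PP(S\in E_j)\le2\delta_0/\Delta$ for one of them. With $\delta=j\delta_0$, Lemma~\ref{lem:compare} yields
\[
\PP(v_{2n}\le n^\gamma)\;\le\;\frac1n+\frac{8\delta_0}\Delta+8\varepsilon\;\le\;Cn^{-c}\,.
\]
The Borel--Cantelli lemma along powers of two and the monotonicity of $v_n$ show that, almost surely, $v_m\ge(m/4)^\gamma$ for all large $m$. We conclude by letting $\gamma$ increase to $2/3$.
\end{proof}

\appendix

\section{Proof of Proposition~\ref{prop:speed}}\label{sec:speed}

We use only~\eqref{eq:drift} and Lemma~\ref{lem:count}, neither of which relies on the proposition. Let $R_k=|X_k-X_m|$ and $R=\max_{m\le k\le m+t}R_k$.

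Cover $\mathbb S$ by six closed arcs of length $\pi/3$. Each $N_k$ meets at least one of them, and $h_{m+t}(u)\le R$ for every $u\in\mathbb S$. Apply Lemma~\ref{lem:count} to each arc with $a=t/12$. Outside an event of probability $6e^{-ct}$ we obtain $t\le6(80R+t/12)$, that is, $R\ge t/960$.

Since $\nu_k\in N_k$, we have $\nu_k\cdot(X_k-X_m)\ge0$ for $k>m$. By~\eqref{eq:drift} and the convexity of the norm, $(R_k)_{k\ge m}$ is a submartingale, and its increments are bounded by one. Azuma's inequality and a union bound over $k$ give
\[
\PP\big(R_{m+t}\le R-t/2000\big)\;\le\;t\,e^{-ct}\,.
\]
As $1/960-1/2000>c_0$, the proposition follows. \qed

\begin{thebibliography}{10}

\bibitem{ABV}
O.~Angel, I.~Benjamini and B.~Vir\'ag.
\newblock Random walks that avoid their past convex hull.
\newblock \emph{Electron. Commun. Probab.}, 8:6--16, 2003.

\bibitem{Chatterjee}
S.~Chatterjee.
\newblock A general method for lower bounds on fluctuations of random variables.
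\newblock \emph{Ann. Probab.}, 47:2140--2171, 2019.

\bibitem{CMW}
F.~Comets, M.~V. Menshikov and A.~R. Wade.
\newblock Random walks avoiding their convex hull with a finite memory.
\newblock \emph{Indag. Math.}, 31:117--146, 2020.

\bibitem{JS}
J.~Jacod and A.~N. Shiryaev.
\newblock \emph{Limit Theorems for Stochastic Processes}.
\newblock Springer, second edition, 2003.

\bibitem{LNP}
C.~Licea, C.~M. Newman and M.~S.~T. Piza.
\newblock Superdiffusivity in first-passage percolation.
\newblock \emph{Probab. Theory Related Fields}, 106:559--591, 1996.

\bibitem{MW}
N.~D. Mermin and H.~Wagner.
\newblock Absence of ferromagnetism or antiferromagnetism in one- or two-dimensional isotropic Heisenberg models.
\newblock \emph{Phys. Rev. Lett.}, 17:1133--1136, 1966.

\bibitem{Pemantle}
R.~Pemantle.
\newblock A survey of random processes with reinforcement.
\newblock \emph{Probab. Surv.}, 4:1--79, 2007.

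\bibitem{Pfister}
C.-E. Pfister.
\newblock On the symmetry of the Gibbs states in two dimensional lattice systems.
\newblock \emph{Comm. Math. Phys.}, 79:181--188, 1981.

\bibitem{Richthammer}
T.~Richthammer.
\newblock Translation-invariance of two-dimensional Gibbsian point processes.
\newblock \emph{Comm. Math. Phys.}, 274:81--122, 2007.

\bibitem{Zerner}
M.~P.~W. Zerner.
\newblock On the speed of a planar random walk avoiding its past convex hull.
\newblock \emph{Ann. Inst. H. Poincar\'e Probab. Statist.}, 41:887--900, 2005.

\end{thebibliography}

\end{document}
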